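\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{convent}[thm]{Convention}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tor}{\mathbb T}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Approximating Pontryagin forms by polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cheeger expressed the $L$-classes of a polyhedron through the $\eta$-invariants of its links. We prove that his formula is a discretisation of the Chern--Weil formula, in every dimension and every degree: \emph{when fat polyhedra of mesh $\rho$ approximate a closed Riemannian manifold, Cheeger's cycles converge to the Hirzebruch $L$-forms, with an error $O(\rho)$.}
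\end{abstract}

\maketitle

A polyhedron carries two families of curvatures. The first is built from angles and begins with Regge's scalar curvature \cite{Re}. Cheeger, M\"uller and Schrader \cite{CMS} proved that it converges to the Lipschitz--Killing curvatures. The second, found by Cheeger \cite{Ch}, is built from spectra and represents the $L$-classes. To our knowledge, its convergence to the $L$-forms has remained open, even in dimension four. We prove it here.

We start from the picture developed by Meyer and Toubiana \cite{MT} in their proof of Regge's theorem. Magnified to unit size, each star of a good approximation is within $O(\rho^2)$ of a flat one. This small discrepancy is recorded by a number attached to a simplex, and the smooth curvature is recovered by adding these numbers. They treat codimension $2$, where the number is the angle of a holonomy. We treat codimension $4k$, where no such elementary expression is available.

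\tableofcontents

\part*{Introduction}

\begin{convent}
A \emph{polyhedron} $(K,l)$ is a closed connected oriented combinatorial $n$-manifold $K$, with edge lengths $l$ that make each simplex Euclidean. We fix $k$ with $1\leq k\leq n/4$ and set
\[
q=4k,\qquad m=n-4k .
\]
\end{convent}

Let $X$ be an oriented polyhedral cone of dimension $q$ whose link is a PL sphere. Denote by $\Delta$ its Hodge Laplacian on $L^2$ forms, by $\tau$ the involution that defines the signature operator, and by $\chi$ the indicator function of a ball around the apex.

\begin{defn}\label{def:eta}
\emph{Cheeger's invariant} of $X$ is
\[
\eta(X)=\lim_{t\to0}\Tr(\chi\,\tau\,e^{-t\Delta}).
\]
For an oriented $m$-simplex $\sigma$ of a polyhedron, $\eta_\sigma$ is the invariant of the normal cone of $\sigma$. The \emph{Cheeger chain} is
\[
\Lc(K,l)=\sum_{\dim\sigma=m}\eta_\sigma\,\sigma .
\]
\end{defn}

The limit is the contribution of the apex to the heat equation formula for the signature. Cheeger identifies it with the $\eta$-invariant of the link, up to the choice of sign convention. It depends only on the oriented metric cone, is unchanged by dilations, and changes sign with the orientation. We use his theorem in the following form.

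\begin{fact}[{Cheeger \cite[\S9]{Ch}}]\label{cheeger}
For every polyhedron, $\Lc(K,l)$ is a cycle, and its homology class is Poincar\'e dual to the Hirzebruch class $L_k(K)$. In particular, if $n=4k$, the sum of the $\eta_\sigma$ is the signature.
\end{fact}

\begin{defn}\label{def:regular}
Let $(M,g)$ be a closed connected oriented Riemannian $n$-manifold. A \emph{$\Lambda$-regular triangulation of mesh $\rho$} is a simplicial complex $K$, made of regular Euclidean simplices of side $\rho$, together with a homeomorphism $T:K\to M$ which is smooth on each $n$-simplex and satisfies there
\[
\|dT\|\leq\Lambda,\qquad \|(dT)^{-1}\|\leq\Lambda,\qquad \|\nabla dT\|\leq\Lambda .
\]
We orient $K$ through $T$. The \emph{geodesic lengths} are $l_{vw}=d_g(Tv,Tw)$.
\end{defn}

The estimates of \cite[Part 1]{MT} show that triangulations by uniformly thick Riemannian barycentric simplices of comparable sizes are regular, with $\Lambda$ independent of $\rho$. So are the regular subdivisions of any fixed smooth triangulation (see section \ref{sec:subdiv}).

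Write $L_k(g)$ for the Hirzebruch form of degree $4k$ of the Levi-Civita connection. For a form $\omega$, let $V_\rho(\omega)$ be the volume of the $\Lambda\rho$-neighbourhood of the support of $d\omega$.

\begin{thm}\label{main}
Given $(M,g)$ and $\Lambda$, there exist $C,\delta_0>0$ with the following property. Let $(T,K)$ be a $\Lambda$-regular triangulation of mesh $\rho$, let $\rho^2\leq\delta\leq\delta_0$, and let $l$ differ from the geodesic lengths by at most $\delta\rho$. Then $(K,l)$ is a polyhedron and

$(i)$ $|\eta_\sigma|\leq C\,\delta^{2k}$ for every $m$-simplex $\sigma$;

$(ii)$ for every smooth $m$-form $\omega$ on $M$,
\[
\Big|\sum_\sigma\eta_\sigma\int_{T(\sigma)}\omega-\int_M L_k(g)\wedge\omega\Big|
\leq C\,\delta^{2k}\rho^{1-4k}\,\|d\omega\|_\infty\,V_\rho(\omega).
\]
For the geodesic lengths, taking $\delta=\rho^2$, the Cheeger chains thus have bounded mass and converge to $L_k(g)$ at the rate $O(\rho)$.
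\end{thm}

In top degree we get a statement of the same shape as Regge's theorem.

\begin{cor}\label{cor}
Assume that $n=4k$ and that $l$ is given by the geodesic lengths. For any compact domain $D\subset M$ with smooth boundary,
\[
\sum_{T(v)\in D}\eta_v=\int_D L_k(g)+O(\rho).
\]
If $g$ is a product near $\partial D$, this sum converges to $\operatorname{sign}(D)+\eta_{\rm APS}(\partial D)$, where $\eta_{\rm APS}$ is the invariant of Atiyah, Patodi and Singer.
\end{cor}

\begin{rem}
Take $\omega=\varphi\,f^*(dy_1\wedge\dots\wedge dy_m)$, with $f$ a submersion to $\R^m$ near the support of $\varphi$. The sum in $(ii)$ is then the integral over $y$ of the numbers $\eta_\sigma$, weighted by $\varphi$ and by the indices of intersection of $T(\sigma)$ with the fibre $f^{-1}(y)$. These $4k$-dimensional fibres play the role of the test squares of \cite{MT}.
\end{rem}

The difficulty is one of orders of magnitude. There are about $\rho^{-n}$ simplices of dimension $m$, each of volume about $\rho^m$. Bounded mass therefore calls for $\eta_\sigma=O(\rho^{4k})$, whereas a star is only $O(\rho^2)$ away from a flat one. The gap is closed by the theorem of part \ref{part1}. Call the edge lengths of a star \emph{flat} if they come from a simplexwise linear embedding of this star in $\R^n$.

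\begin{thm}\label{flat}
As a function of the squared edge lengths of the star of $\sigma$, the invariant $\eta_\sigma$ is real analytic near every flat point. At such a point it vanishes, together with all its derivatives of order less than $2k$.
\end{thm}

\noindent\emph{Nota Bene.} The closest earlier results are Fact \ref{cheeger}, which determines the homology class of $\Lc$, and the convergence theorems of \cite{CMS} and \cite{MT}. Those theorems, like the finite element estimates of \cite{GN}, concern quantities given by explicit expressions in the angles and lengths. The combinatorial formulae for Pontryagin classes (see \cite{GM} and the survey \cite{Ga}) aim at classes and not at forms. Discrete index theory, for which see the recent \cite{FM}, aims at the integer index. Following Teleman \cite{Te} and Hilsum \cite{Hi}, local formulae for the $L$-classes of a fixed Lipschitz metric were obtained in \cite{CST} and \cite{MW}. Here the metric varies and the singularities become dense.

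Several tools are borrowed. The magnification of stars and the use of regular subdivisions follow \cite{MT}. The vanishing of the signature density along a Euclidean factor is Cheeger's observation. The counting of directions in section \ref{sec:reflection} is a nonlocal version of Gilkey's argument \cite{Gi,ABP}. Holomorphic perturbations of $d+d^*$ by bounded coefficients are studied in \cite{AKM}. The zigzag argument of section \ref{sec:lattice} comes from the theory of null Lagrangians \cite{BCO}.

\medskip
In part \ref{part1}, section \ref{sec:measurable} studies a localised trace of the resolvent for metrics that are merely measurable, and shows that its Taylor series at the Euclidean metric begins in degree $2k$. Section \ref{sec:cones} passes from this trace to $\eta$ and proves theorem \ref{flat}.

In part \ref{part2}, section \ref{sec:lengths} shows that changing the lengths modifies $\Lc$ by the boundary of a small chain. In section \ref{sec:subdiv} we subdivide repeatedly and obtain a limit form, polynomial in the curvature, which might depend on the lattice used. Section \ref{sec:lattice} shows that it does not, and section \ref{sec:end} identifies it with $L_k(g)$. An elementary lemma on stars is left to the appendix.

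\part{Cheeger's invariant of an almost flat cone}\label{part1}

\section{Measurable metrics close to the Euclidean one}\label{sec:measurable}

\subsection{A resolvent which is holomorphic in the metric}

\begin{nota}
Let $\Tor=\R^q/(10\Z)^q$ and $H=L^2(\Tor;\bigwedge^*\C^q)$, with the Euclidean inner product. Let $d$ be the exterior derivative with its maximal domain, $d^*$ its adjoint, and $\tau=i^{p(p-1)+2k}*$ on $p$-forms. Let $\chi$ be the indicator function of the unit ball centred at $0$.

For a bounded measurable field $g$ of \emph{complex} symmetric matrices close to $1$, set
\[
A=A(g)=(\det g)^{1/2}\,{\textstyle\bigwedge^*}(g^{-1}).
\]
This is a holomorphic $O(q)$-equivariant function of $g$. Fix $\varepsilon>0$ so small that $\|g-1\|_\infty\leq\varepsilon$ implies $\|A^{\pm1}-1\|\leq1/2$. In this part, $g$ always satisfies this bound.
\end{nota}

When $g$ is real, its $L^2$ product is $\langle A\,\cdot,\cdot\rangle$, its involution is $\tau A$, and the adjoint of $d$ is $d_g^*=A^{-1}d^*A$. We then put $D_g=d+d_g^*$ and $\Delta_g=D_g^2$.

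For $0<s\leq1$, introduce the Fourier multipliers
\begin{align*}
V&=(1+s\,d^*d)^{-1/2},& J&=(V,\sqrt s\,dV),\\
V'&=(1+s\,dd^*)^{-1/2},& J'&=(V',\sqrt s\,d^*V').
\end{align*}
Both $J$ and $J'$ are isometries from $H$ into $H\oplus H$. Letting $A$ act diagonally on $H\oplus H$, define
\[
R'=V(J^*AJ)^{-1}VA,\qquad R''=A^{-1}V'(J'^*A^{-1}J')^{-1}V',\qquad R_s=R'+R''-1 .
\]
Since $J^*AJ=1+J^*(A-1)J$, and similarly for $J'$, the two inverses are given by Neumann series which converge uniformly in $s$. By construction, $u=R'f$ and $w=AR''f$ are the weak solutions of
\begin{equation}\label{weak}
Au+s\,d^*A\,du=Af,\qquad A^{-1}w+s\,dA^{-1}d^*w=f .
\end{equation}
For real $g$ this says that $R'=(1+s\,d_g^*d)^{-1}$ and $R''=(1+s\,dd_g^*)^{-1}$. The Hodge decomposition then gives $R_s=(1+s\Delta_g)^{-1}$.

\begin{lem}\label{schatten}
Set $N=q+1$. The trace norm of $R_s^N$ is at most $Cs^{-N/2}$, uniformly in $g$.
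\end{lem}

\begin{proof}
Let $u=R_sf$. By \eqref{weak}, the form $R''f-f$ is exact and the form $A(R'f-f)$ is coexact. Hence $du=dR'f$ and $d^*Au=d^*AR''f$, so that
\[
\|u\|+\|du\|+\|d^*Au\|\leq Cs^{-1/2}\|f\| .
\]
Let $P$ be the Euclidean orthogonal projection onto the exact forms. The form $(1-P)u$ is coclosed and its differential is $du$. The form $PAu$ is closed and its codifferential is $d^*Au$. On the flat torus, their sum $(1+P(A-1))u$ therefore has $H^1$ norm at most $Cs^{-1/2}\|f\|$.

The operator $1+P(A-1)$ has an inverse of norm at most $2$. So $R_s$ factors through the inclusion of $H^1$ in $L^2$, and this inclusion lies in the Schatten class of exponent $q+1$. H\"older's inequality concludes.
\end{proof}

\begin{defn}
Set $F_s(g)=\Tr(\chi\,\tau A\,R_s^N)$.
\end{defn}

Let $e_{\xi,I}$ be the orthonormal basis of $H$ formed by the normalised exponentials $e^{i\xi\cdot x}dx^I$. Then
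\begin{equation}\label{fourier}
F_s=\sum_\xi f_\xi,\qquad f_\xi(g)=\sum_I\langle\chi\,\tau A\,R_s^Ne_{\xi,I},e_{\xi,I}\rangle .
\end{equation}
Each $f_\xi$ is holomorphic on any finite dimensional affine family of $g$, and $\sum|f_\xi|\leq Cs^{-N/2}$ by lemma \ref{schatten}. By Vitali's theorem, the series converges locally uniformly on such a family. Thus $F_s$ is holomorphic there, and its Taylor coefficients may be computed term by term.

\subsection{A reflection removes the first $2k$ terms}\label{sec:reflection}

\begin{prop}\label{order}
For every bounded measurable field $h$ of symmetric matrices, the function $z\mapsto F_s(1+zh)$ vanishes to order at least $2k$ at $z=0$.
\end{prop}

\begin{proof}
It is enough to treat one $f_\xi$. Fix $j\leq2k-1$ and expand $A^{\pm1}$ and the Neumann series. The coefficient of $z^j$ in $AR_s^N$ is a finite sum of words. The letters are multiplications by equivariant polynomials in $h(x)$, and the multipliers $V,V',J,J'$ or their adjoints, whose symbols are $O(q)$-equivariant functions of the frequency.

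If fields $h_\nu$ converge to $h$ boundedly almost everywhere, these words converge strongly. We may therefore assume that $h$ is a trigonometric polynomial. After polarisation, it remains to evaluate a $j$-linear expression on the fields
\[
h_i=(a_i\otimes a_i)\,e^{i\xi_i\cdot x},\qquad a_i\in\R^q,\quad i=1,\dots,j .
\]
Each word then sends $e^{i\xi\cdot x}\alpha$ to $e^{i(\xi+\xi_1+\dots+\xi_j)\cdot x}B\alpha$. Here $B$ is an endomorphism of $\bigwedge^*\C^q$ which depends equivariantly on the vectors $\xi,\xi_1,\dots,\xi_j,a_1,\dots,a_j$. The contribution of the word to $f_\xi$ is a Fourier coefficient of $\chi$ multiplied by $\operatorname{tr}(\tau B)$.

These vectors number $2j+1\leq q-1$, so some reflection of $\R^q$ fixes them all. This reflection commutes with $B$ and anticommutes with $\tau$. Hence $\operatorname{tr}(\tau B)=0$.
\end{proof}

\section{Polyhedral cones close to Euclidean space}\label{sec:cones}

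\begin{nota}
Fix a complete simplicial fan in $\R^q$. Let $\mathcal V$ be the finite dimensional space of real symmetric tensors $h$ which are constant on each $q$-dimensional cone of the fan, and whose restrictions to common faces agree. For small $h\in\mathcal V$, the metric $1+h$ defines a polyhedral cone $X_h$, and we write $\eta(h)=\eta(X_h)$.

We transplant the apex to $\Tor$ by setting $g_h=1+h$ on the ball of radius $4$ and $g_h=1$ elsewhere. Put
\[
E_h(t)=\Tr(\chi\,\tau A\,e^{-t\Delta_{g_h}}).
\]
\end{nota}

Cheeger works on the complement of the singular set. For manifolds, the minimal and maximal extensions of $d$ from this complement coincide \cite{Ch}. Our $d$ lies between them, so his Laplacian is ours.

\subsection{The heat trace reaches its limit exponentially fast}

\begin{lem}\label{exp}
There are $C,c>0$ such that $|E_h(t)-\eta(h)|\leq Ce^{-c/t}$ for all $t>0$ and all $h$ in a neighbourhood of $0$ in $\mathcal V$.
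\end{lem}

\begin{proof}
Write $D=D_{g_h}$. For a Lipschitz function $f$, the commutator $[D,f]$ is Clifford multiplication by $df$. The wave group of $D$ therefore has propagation speed at most one (see \cite{Hi,MM}).

Choose an even smooth function $\psi$, supported in $[-1,1]$ and equal to $1$ near $0$. For $r>0$ set
\[
\phi_{t,r}(x)=(4\pi t)^{-1/2}\int_\R\psi(u/r)\,e^{-u^2/4t}\cos(ux)\,du .
\]
For $t\leq1$ and $r$ in a compact subset of $]0,\infty[$, integration by parts gives
\[
|e^{-tx^2}-\phi_{t,r}(x)|\leq Ce^{-c/t}(1+x^2)^{-N}.
\]
Consider the measure $\mu_{t,r}(S)=\Tr(1_S\,\tau A\,\phi_{t,r}(D))$, and let $B_a$ be the Euclidean ball of radius $a$. By lemma \ref{schatten},
\begin{equation}\label{cut}
|E_h(t)-\mu_{t,r}(B_1)|\leq Ce^{-c/t}.
\end{equation}
The measure $\mu_{t,r}$ has an integrable density. By finite propagation, its restriction to $S$ depends only on the oriented $r$-neighbourhood of $S$.

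Every point $x\neq0$ lies in the open star of a ray of the fan. For the metric $1+h$, this star is isometric to an open subset of a product $\R\times Y$. By compactness there is a small $r_0>0$, independent of $h$, such that each ball of radius $10r_0$ centred in $B_2\setminus B_{1/4}$ lies in one of these stars. Let $r\leq r_0$. Near the centre of such a ball, the density of $\mu_{t,r}$ is invariant under small translations of the factor $\R$. It is odd under the reflections of this factor, which reverse the orientation. So it vanishes on $B_2\setminus B_{1/4}$.

For $1\leq\lambda\leq2$, dilating the cone now gives
\[
\mu_{t,r_0}(B_1)=\mu_{t/\lambda^2,\,r_0/\lambda}(B_{1/\lambda})=\mu_{t/\lambda^2,\,r_0/\lambda}(B_1).
\]
With \eqref{cut}, we get $|E_h(t)-E_h(t/\lambda^2)|\leq Ce^{-c/t}$ for $t\leq1$. Hence $E_h(t)$ has a limit as $t\to0$, and reaches it at the stated rate.

The same argument shows that this limit depends neither on the shape of the cutoff nor on the metric away from the apex. It is thus $\eta(h)$. For $t\geq1$, the function $E_h(t)$ is bounded by lemma \ref{schatten}.
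\end{proof}

\begin{cor}\label{resolv}
For these $h$ and for $0<s\leq1$, one has $|F_s(g_h)-\eta(h)|\leq Ce^{-c/\sqrt s}$.
\end{cor}

\begin{proof}
By lemma \ref{schatten}, the trace norm of $e^{-t\Delta_{g_h}}$ is at most $C(1+t^{-N/2})$. This allows us to write
\[
F_s(g_h)=\frac1{(N-1)!}\int_0^\infty e^{-u}u^{N-1}E_h(su)\,du .
\]
Apply lemma \ref{exp} and the inequality $u/2+c/(su)\geq\sqrt{2c/s}$.
\end{proof}

\subsection{Completing the proof of theorem \ref{flat}}

\begin{proof}
Choose linear coordinates on $\mathcal V$, and a small polydisc $\Pi$ centred at $0$ in $\mathcal V\otimes\C$. Set $s_j=j^{-2}$ and
\[
G_j(h)=F_{s_{j+1}}(g_h)-F_{s_j}(g_h).
\]
The function $G_j$ is holomorphic on $\Pi$ and bounded there by $Cj^N$. At the real points of $\Pi$ it is bounded by $Ce^{-cj}$, by corollary \ref{resolv}. Apply the two constants theorem \cite[\S4.3]{Ra} in each variable in turn. It gives $\theta>0$, independent of $j$, such that
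\[
|G_j|\leq C\,j^{N}e^{-\theta cj}\qquad\text{on }\tfrac12\Pi .
\]
So the functions $F_{s_j}(g_h)$ converge uniformly on $\frac12\Pi$ to a holomorphic extension of $\eta(h)$. Each of them vanishes to order $2k$ at $0$ by proposition \ref{order}, and therefore so does $\eta(h)$.

Now let $\ell_0$ be the squared lengths of a flat star of $\sigma$ in $\R^n$. Projecting along $\sigma$ gives a complete simplicial fan in $\R^q$. For squared lengths $\ell$ close to $\ell_0$, the normal cone of $\sigma$ is this same fan with a metric $1+h(\ell)$, where $h(\ell)\in\mathcal V$. Indeed, on each simplex this metric is the quotient of the Euclidean metric defined by $\ell$, and these quotients agree on common faces. The map $h(\ell)$ is rational in $\ell$ and $h(\ell_0)=0$. Since $\eta_\sigma=\eta(h(\ell))$, the theorem follows.
\end{proof}

\part{Approximating the $L$-form}\label{part2}

From now on, $g$ is again a smooth metric on a closed $n$-manifold $M$. Constants depend only on $(M,g)$ and $\Lambda$. For a chain $Z$ in $K$, we write $Z(\omega)=\int_{T(Z)}\omega$.

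\section{Changing the lengths on a fixed triangulation}\label{sec:lengths}

\begin{defn}
Let $(T,K)$ be $\Lambda$-regular of mesh $\rho$. Lengths $l$ on $K$ are \emph{$\delta$-admissible} if there are points $x_v\in M$, one for each vertex, such that
\[
d_g(x_v,Tv)\leq\varepsilon_0\rho,\qquad |l_{vw}-d_g(x_v,x_w)|\leq\delta\rho
\]
for all vertices $v$ and all edges $vw$. The constant $\varepsilon_0$ is the one given by the next lemma.
\end{defn}

\begin{lem}\label{stars}
There are $\varepsilon_0,\delta_1>0$ and a compact set $\mathcal S$ of flat stars, of finitely many combinatorial types, with the following property. If $\rho^2\leq\delta\leq\delta_1$ and $l$ is $\delta$-admissible, then $(K,l)$ is a polyhedron. Moreover, on the star of each $m$-simplex, the numbers $l^2/\rho^2$ are within $C\delta$ of the squared lengths of an element of $\mathcal S$.
\end{lem}

The proof is given in appendix \ref{app}. Theorem \ref{flat}, Taylor's formula and the compactness of $\mathcal S$ now give, after decreasing $\delta_1$,
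\begin{equation}\label{size}
|\eta_\sigma|\leq C\,\delta^{2k}\qquad\text{for all $\delta$-admissible lengths.}
\end{equation}

\begin{prop}\label{compare}
Let $l$ and $l'$ be $\delta$-admissible, with $\rho^2\leq\delta\leq\delta_1$. Then
\[
\Lc(K,l')-\Lc(K,l)=\partial B,
\]
where the coefficients of the simplicial chain $B$ are at most $C\delta^{2k}$ in absolute value. Consequently,
\[
|\Lc(K,l')(\omega)-\Lc(K,l)(\omega)|\leq C\,\delta^{2k}\rho^{1-4k}\,\|d\omega\|_\infty V_\rho(\omega).
\]
\end{prop}

\begin{proof}
Write $l_{vw}=d_g(x_v,x_w)+r_{vw}$ and $l'_{vw}=d_g(x'_v,x'_w)+r'_{vw}$. Enumerate the vertices as $v_1,v_2,\dots$. At step $i$, replace $x_{v_i}$ by $x'_{v_i}$, and replace $r$ by $r'$ on the edges issuing from $v_i$. This leads from $l$ to $l'$ through $\delta$-admissible lengths.

Step $i$ changes only the simplices that contain $v_i$. It therefore modifies $\Lc$ by a chain $Z_i$ supported in the closed star of $v_i$. By Fact \ref{cheeger}, $Z_i$ is a cycle, and the sum of its coefficients is zero if $m=0$. So $Z_i$ is the boundary of its cone $B_i$ with apex $v_i$. By \eqref{size}, the coefficients of $B_i$ are at most $C\delta^{2k}$. An $(m+1)$-simplex can occur in $B_i$ only if $v_i$ is one of its vertices. Hence $B=\sum B_i$ has the required bound.

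At most $C\rho^{-n}V_\rho(\omega)$ simplices meet the support of $d\omega$, and each $(m+1)$-simplex has volume at most $C\rho^{m+1}$. Stokes' formula gives the last inequality.
\end{proof}

\section{Regular subdivisions, magnified}\label{sec:subdiv}

\subsection{The cycles form a Cauchy sequence}

\begin{defn}
The \emph{standard triangulation} of $\R^n$ is cut out by the hyperplanes $x_a\in\Z$ and $x_a-x_b\in\Z$. It is invariant under integer translations and under permutations of the coordinates. The vertices of each of its simplices are totally ordered by the product order.

Order the vertices of each simplex of $K$, compatibly with faces. Use this order to identify each $n$-simplex affinely with $\{\rho\geq x_1\geq\dots\geq x_n\geq0\}$. Cut it by the standard triangulation scaled by $\rho_j=2^{-j}\rho$. These subdivisions agree on faces \cite{Fr} and define a complex $K_j$.

We call $l_j$ the geodesic lengths of $(T,K_j)$, and put $\Lc_j=\Lc(K_j,l_j)$. On the image of each $n$-simplex of $K$, let $e_T$ be the frame $(dT(\partial/\partial x_a))_a$.
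\end{defn}

The complex $K_{j+1}$ subdivides $K_j$, and its new vertices are the midpoints of the edges of $K_j$. The simplices of all the $K_j$ come in finitely many shapes. Thus $(T,K_j)$ is $c(n)\Lambda$-regular of mesh $\rho_j$, once its simplices are parametrised by regular ones. We use the constants of section \ref{sec:lengths} for this larger value of $\Lambda$, and assume $\rho$ small.

\begin{lem}\label{cauchy}
One has $|\Lc_{j+1}(\omega)-\Lc_j(\omega)|\leq C\rho_j\|d\omega\|_\infty V_\rho(\omega)$.
\end{lem}

\begin{proof}
Let $\tilde l$ be the lengths induced on $K_{j+1}$ by the polyhedron $(K_j,l_j)$. An $m$-simplex of $K_{j+1}$ which lies in an $m$-simplex of $K_j$ has the same normal cone as the latter. For any other $m$-simplex, the normal cone splits off a line. It then has an isometry reversing orientation, and its invariant is zero. So $\Lc(K_{j+1},\tilde l)$ is simply $\Lc_j$ subdivided.

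To a new vertex $v$, attach the geodesic midpoint $x_v$ of the ends of the corresponding edge. For an old vertex, take $x_v=Tv$. The bound on $\nabla dT$ gives $d_g(x_v,Tv)\leq C\rho_j^2$.

Take normal coordinates at a vertex of a simplex of $K_j$. On this simplex the metric is $1+O(\rho_j^2)$ and the Christoffel symbols are $O(\rho_j)$. Geodesic distances and geodesic midpoints therefore differ from Euclidean ones by $O(\rho_j^3)$. Since $\tilde l^{\,2}$ is a linear function of $l_j^2$, we get
\[
\tilde l_{vw}=d_g(x_v,x_w)+O(\rho_j^3).
\]
Hence $\tilde l$ is $C\rho_j^2$-admissible on $K_{j+1}$, and so is $l_{j+1}$. Apply proposition \ref{compare}.
\end{proof}

The currents $\Lc_j$ thus converge to a current $\Lc_\infty^T$, and
\begin{equation}\label{tolimit}
|\Lc_0(\omega)-\Lc^T_\infty(\omega)|\leq C\rho\,\|d\omega\|_\infty V_\rho(\omega).
\end{equation}

\subsection{The limit is a polynomial in the curvature}

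\begin{defn}\label{defQ}
Let $W$ be an oriented Euclidean $n$-space, $e$ a basis of $W$ and $R$ an algebraic curvature tensor on $W$. Transport the standard triangulation to $W$ by means of $e$. For an $m$-simplex $\sigma$ whose least vertex is $0$, give each edge $yy'$ of its star the squared length
\[
|y-y'|^2-\tfrac t3\,\langle R(y,y')y',y\rangle .
\]
By theorem \ref{flat}, one has $\eta_\sigma=t^{2k}p_\sigma(e,R)+O(t^{2k+1})$. The coefficient $p_\sigma$ is smooth in $e$ and is a homogeneous polynomial of degree $2k$ in $R$.

Define $Q(e,R)\in\bigwedge^{4k}W^*$ by asking that, for every constant $m$-form $\omega$,
\[
Q(e,R)\wedge\omega=\frac1{|\det e|}\Big(\sum_\sigma p_\sigma(e,R)\int_\sigma\omega\Big)\vol_W .
\]
The sum is over the $m$-simplices with least vertex $0$.
\end{defn}

\begin{lem}\label{sym}
The form $Q(e,R)$ does not change when the vectors of $e$ are permuted, or when they are all multiplied by the same $\lambda>0$. Moreover, $Q(ue,uR)=u\,Q(e,R)$ for every $u\in O(W)$.
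\end{lem}

\begin{proof}
A permutation preserves the triangulation and the least vertices. Because $\eta_\sigma$ is invariant under dilations, replacing $e$ by $\lambda e$ has the same effect on it as replacing $t$ by $\lambda^2t$. So $p_\sigma$, $\int_\sigma\omega$ and $|\det e|$ are multiplied by $\lambda^{4k}$, $\lambda^m$ and $\lambda^n$ respectively. Finally, an isometry $u$ multiplies both $p_\sigma$ and $\vol_W$ by $\det u$.
\end{proof}

\begin{prop}\label{limit}
Let $R_g$ be the curvature tensor of $g$. Then
\[
\Lc^T_\infty(\omega)=\int_M Q(e_T,R_g)\wedge\omega .
\]
\end{prop}

\begin{proof}
We keep $K$ fixed and let $j\to\infty$. Consider the $m$-simplices of $K_j$ whose stars meet the $(n-1)$-skeleton of $K$. There are $O(\rho_j^{1-n})$ of them, so by \eqref{size} they contribute $O(\rho_j)$ to $\Lc_j(\omega)$.

Let $\sigma$ be any other $m$-simplex, $v$ its least vertex and $x=Tv$. In normal coordinates at $x$, magnified by $1/\rho_j$, the vertices of its star are within $O(\rho_j)$ of those of a star of the lattice generated by $e_T(x)$. For bounded $y,y'$, one has the classical expansion
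\[
\rho_j^{-2}\,d_g(\exp_x\rho_jy,\exp_x\rho_jy')^2
=|y-y'|^2-\tfrac{\rho_j^2}3\langle R_g(y,y')y',y\rangle+O(\rho_j^3).
\]
We apply theorem \ref{flat} at the flat star formed by the actual magnified vertices, and get
\[
\eta_\sigma=\rho_j^{4k}\,p_\sigma(e_T(x),R_g(x))+O(\rho_j^{4k+1}).
\]
A cell of the lattice has volume $\rho_j^n|\det e_T(x)|(1+O(\rho_j))$. Up to $O(\rho_j)$, the number $\Lc_j(\omega)$ is therefore a Riemann sum for the stated integral.
\end{proof}

\section{The limit does not remember the lattice}\label{sec:lattice}

Fix $W$ and $R$. On the set of positive bases of $W$, define
\[
f(e)=\det(e)\,Q(e,R).
\]
For $a\in W$ and a linear form $\lambda=\sum\lambda_bx_b$ on $\R^n$, let $e+a\lambda$ denote the system $(e_b+\lambda_ba)_b$.

\begin{lem}\label{zigzag}
Let $\lambda$ be one of the forms $x_b$ or $x_b-x_c$. For every positive basis $e$ and every sufficiently small $a$,
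\[
f(e+a\lambda)+f(e-a\lambda)=2f(e).
\]
\end{lem}

\begin{proof}
Take $M=\R^n/\Z^n$. Choose a metric $g$ for which, at the origin, the tangent space with its coordinate frame $\partial$ and its curvature tensor is isometric to $(W,e,R)$. View $a$ as a constant vector field.

Let $1/\rho$ be a large even integer. Let $K$ be the standard triangulation scaled by $\rho$, with its natural orders, and let $T$ be the identity. Let $\zeta$ be the $2$-periodic function equal to $|t|$ on $[-1,1]$, and set
\[
T'(x)=x+\rho\,\zeta(\lambda(x)/\rho)\,a .
\]
The map $T'$ is affine on each simplex of $K$. Its differential is $1+a\otimes\lambda$ on half of the volume and $1-a\otimes\lambda$ on the other half. For small $a$, both $(T,K)$ and $(T',K)$ are $\Lambda$-regular, with $\Lambda$ independent of $\rho$.

Let $l$ and $l'$ be their geodesic lengths. For small $a$, both are $\rho^2$-admissible for $(T,K)$. By proposition \ref{compare}, the images under $T$ of $\Lc(K,l)$ and $\Lc(K,l')$ differ by $O(\rho)$ on each test form.

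The cycle $\Lc(K,l')$ has bounded mass by \eqref{size}. The linear homotopy from $T$ to $T'$ has uniformly bounded derivatives and moves points by $O(\rho)$. So the images of this cycle under $T$ and $T'$ differ by the boundary of a current of mass $O(\rho)$.

Combining these two remarks with \eqref{tolimit} and proposition \ref{limit}, we obtain
\[
\int_M Q(e_{T'},R_g)\wedge\omega-\int_M Q(\partial,R_g)\wedge\omega=O(\rho).
\]
Up to a permutation, the frame $e_{T'}$ equals $\partial\pm a\lambda$. These two values are taken on alternating slabs of width $O(\rho)$, which occupy the fractions $\frac12\det(1\pm a\otimes\lambda)$ of the volume of the target. Letting $\rho\to0$, we find that, at every point,
\[
\tfrac12\sum_\pm\det(1\pm a\otimes\lambda)\,Q(\partial\pm a\lambda,R_g)=Q(\partial,R_g).
\]
Evaluate at the origin and multiply by $2\det e$.
\end{proof}

\begin{prop}\label{indep}
The form $Q(e,R)$ does not depend on $e$.
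\end{prop}

\begin{proof}
Lemma \ref{zigzag} with $\lambda=x_b$ shows that $f$ is locally affine in each vector $e_b$. The set of positive bases is connected, so $f$ is a polynomial, affine in each $e_b$. By lemma \ref{sym}, $f$ is homogeneous of degree $n$. It is therefore multilinear.

Now take $\lambda=x_b-x_c$. The term of degree two in $a$ in lemma \ref{zigzag} shows that $f$ vanishes when $e_b=e_c=a$. Thus $f$ is alternating, and is a constant multiple of $\det(e)$. Hence $Q$ is constant on positive bases. By its invariance under permutations, it is constant on all bases.
\end{proof}

\section{Identifying the limit}\label{sec:end}

We may now write $Q(R)$. By lemma \ref{sym}, this is an $O(n)$-equivariant homogeneous polynomial of degree $2k$ in the curvature tensor, with values in $4k$-forms. We use two classical results.

\begin{fact}[{Gilkey \cite{Gi}, see \cite[\S2]{ABP}}]\label{gilkey}
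Every such polynomial is a linear combination of products of Pontryagin forms.
\end{fact}

\begin{fact}[{Thom, see \cite[Theorem 16.8]{MS}}]\label{thom}
If a linear combination of the Pontryagin numbers of degree $4k$ vanishes on all the products $\C P^{2k_1}\times\dots\times\C P^{2k_r}$ with $k_1+\dots+k_r=k$, its coefficients are all zero.
\end{fact}

\begin{prop}\label{QL}
For every metric $g$, one has $Q(R_g)=L_k(g)$.
\end{prop}

\begin{proof}
By Fact \ref{gilkey}, $Q$ is a universal polynomial in the Pontryagin forms. Let $M$ be any closed connected oriented Riemannian $n$-manifold. Subdividing a smooth triangulation gives a regular triangulation of small mesh. For a closed form $\omega$, the estimate \eqref{tolimit}, propositions \ref{limit} and \ref{indep}, and Fact \ref{cheeger} give
\[
\int_MQ(R_g)\wedge\omega=\Lc_0(\omega)=\int_ML_k(g)\wedge\omega .
\]
Take for $M$ the product of a flat $m$-torus with one of the manifolds of Fact \ref{thom}, and for $\omega$ the volume form of the torus. It follows that the polynomials $Q$ and $L_k$ coincide.
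\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Choose $\delta_0$ so small that the results of sections \ref{sec:lengths} and \ref{sec:subdiv} apply whenever $\rho^2\leq\delta\leq\delta_0$. The lengths $l$ are $\delta$-admissible, with $x_v=Tv$. So lemma \ref{stars} and \eqref{size} give the first assertion and $(i)$.

By proposition \ref{compare}, $\Lc(K,l)(\omega)$ differs from $\Lc_0(\omega)$ by at most
\[
C\delta^{2k}\rho^{1-4k}\|d\omega\|_\infty V_\rho(\omega).
\]
By \eqref{tolimit} and propositions \ref{limit}, \ref{indep} and \ref{QL}, the number $\Lc_0(\omega)$ differs from $\int_ML_k(g)\wedge\omega$ by at most $C\rho\|d\omega\|_\infty V_\rho(\omega)$. Since $\rho\leq\delta^{2k}\rho^{1-4k}$, we get $(ii)$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor}]
Choose a smooth function $\omega$ with values in $[0,1]$ which agrees with $1_D$ outside the $\rho$-neighbourhood of $\partial D$ and satisfies $|d\omega|\leq C/\rho$. Then $V_\rho(\omega)=O(\rho)$, so the error in $(ii)$ is $O(\rho)$.

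This neighbourhood has volume $O(\rho)$. It contains $O(\rho^{1-n})$ vertices, and each of them has $\eta_v=O(\rho^n)$ by $(i)$. Replacing $\omega$ by $1_D$ therefore changes both sides by $O(\rho)$. The last assertion follows from the formula $\operatorname{sign}(D)=\int_DL_k(g)-\eta_{\rm APS}(\partial D)$ of \cite{APS}.
\end{proof}

\section{Appendix}

\subsection{Proof of lemma \ref{stars}}\label{app}

\begin{proof}
Let $v$ be a vertex. For each vertex $w$ of its closed star, set
\[
y_w=\rho^{-1}\exp_{Tv}^{-1}(x_w).
\]
The expansion of the metric in normal coordinates gives
\begin{equation}\label{straight}
l_{ww'}/\rho=|y_w-y_{w'}|+O(\delta+\rho^2).
\end{equation}
On the tangent cone of $K$ at $v$, consider two maps which are linear on each simplicial cone. The first is the differential $S_0$ of $T$ at $v$. The second is the map $S_1$ which sends the edge vector $(w-v)/\rho$ to $y_w-y_v$. By the bound on $\nabla dT$, they differ on each cone by $O(\varepsilon_0+\rho)$ in norm.

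For small $\varepsilon_0$ and $\rho$, all the maps $(1-t)S_0+tS_1$ are thus orientation preserving linear isomorphisms on each $n$-dimensional cone, with uniform bounds. The map $S_0$ has the same local degree at $v$ as the homeomorphism $T$, namely $1$. Hence $S_1$ has degree $1$.

It follows that $S_1$ is onto, and that a generic point has exactly one preimage. The fibres of $S_1$ are finite and its local degree is everywhere positive, so $S_1$ is open. An open map whose generic fibre is a single point is injective. So $S_1$ is a homeomorphism, and the points $y_w$ span a flat star.

The edges of this star have bounded lengths, and its $n$-simplices have volumes bounded from below. Their solid angles at $y_v$ are then bounded from below, so their number is bounded. Up to isometries, the positively oriented stars of degree $1$ that satisfy these bounds form a compact set, and all of them are flat by the previous paragraph.

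Let $\mathcal S$ consist of the stars, inside these, of the $m$-simplices that contain the central vertex. The lemma follows from \eqref{straight} once $\delta_1$ is small enough.
\end{proof}

\begin{thebibliography}{CMS}

\bibitem[ABP]{ABP} M. Atiyah, R. Bott, V. K. Patodi, \emph{On the heat equation and the index theorem}, Invent. Math. 19 (1973), 279--330.

\bibitem[APS]{APS} M. Atiyah, V. K. Patodi, I. M. Singer, \emph{Spectral asymmetry and Riemannian geometry I}, Math. Proc. Cambridge Philos. Soc. 77 (1975), 43--69.

\bibitem[AKM]{AKM} A. Axelsson, S. Keith, A. McIntosh, \emph{Quadratic estimates and functional calculi of perturbed Dirac operators}, Invent. Math. 163 (2006), 455--497.

\bibitem[BCO]{BCO} J. M. Ball, J. C. Currie, P. J. Olver, \emph{Null Lagrangians, weak continuity, and variational problems of arbitrary order}, J. Funct. Anal. 41 (1981), 135--174.

\bibitem[Ch]{Ch} J. Cheeger, \emph{Spectral geometry of singular Riemannian spaces}, J. Differential Geom. 18 (1983), 575--657.

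\bibitem[CMS]{CMS} J. Cheeger, W. M\"uller, R. Schrader, \emph{On the curvature of piecewise flat spaces}, Comm. Math. Phys. 92 (1984), 405--454.

\bibitem[CST]{CST} A. Connes, D. Sullivan, N. Teleman, \emph{Quasiconformal mappings, operators on Hilbert space, and local formulae for characteristic classes}, Topology 33 (1994), 663--681.

\bibitem[Fr]{Fr} H. Freudenthal, \emph{Simplizialzerlegungen von beschr\"ankter Flachheit}, Ann. of Math. 43 (1942), 580--582.

\bibitem[FM]{FM} M. Furuta, S. Matsuo, \emph{The index of mesoscopic Wilson--Dirac operators: I}, arXiv:2611.08266.

\bibitem[Ga]{Ga} A. A. Gaifullin, \emph{Computation of characteristic classes of a manifold from a triangulation of it}, Russian Math. Surveys 60 (2005), 615--644.

\bibitem[GN]{GN} E. S. Gawlik, M. Neunteufel, \emph{Finite element approximation of scalar curvature in arbitrary dimension}, Math. Comp. 94 (2025).

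\bibitem[GM]{GM} I. M. Gelfand, R. D. MacPherson, \emph{A combinatorial formula for the Pontrjagin classes}, Bull. Amer. Math. Soc. 26 (1992), 304--309.

\bibitem[Gi]{Gi} P. B. Gilkey, \emph{Curvature and the eigenvalues of the Laplacian for elliptic complexes}, Adv. Math. 10 (1973), 344--382.

\bibitem[Hi]{Hi} M. Hilsum, \emph{Fonctorialit\'e en $K$-th\'eorie bivariante pour les vari\'et\'es lipschitziennes}, $K$-Theory 3 (1989), 401--440.

\bibitem[MM]{MM} A. McIntosh, A. J. Morris, \emph{Finite propagation speed for first order systems and Huygens' principle for hyperbolic equations}, Proc. Amer. Math. Soc. 141 (2013), 3515--3527.

\bibitem[MT]{MT} D. Meyer, E. Toubiana, \emph{Approximating Riemannian manifolds by polyhedra}, arXiv preprint, April 2022.

\bibitem[MS]{MS} J. Milnor, J. Stasheff, \emph{Characteristic classes}, Princeton University Press, 1974.

\bibitem[MW]{MW} H. Moscovici, F. Wu, \emph{Localization of topological Pontryagin classes via finite propagation speed}, Geom. Funct. Anal. 4 (1994), 52--78.

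\bibitem[Ra]{Ra} T. Ransford, \emph{Potential theory in the complex plane}, Cambridge University Press, 1995.

\bibitem[Re]{Re} T. Regge, \emph{General relativity without coordinates}, Nuovo Cimento 19 (1961), 558--571.

\bibitem[Te]{Te} N. Teleman, \emph{The index of signature operators on Lipschitz manifolds}, Publ. Math. IH\'ES 58 (1983), 39--78.

\end{thebibliography}

\end{document}
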